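\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ve}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\PP}{\mathcal P}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title{Generic compactness and nonexistence for supercritical elliptic equations on compact Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the positive solutions of $\Delta_gu+hu=fu^p$, with $f>0$, beyond the critical Sobolev exponent. On every compact three-manifold and for every $p>5$, the solutions are bounded a priori and finite in number for an open and dense set of functions $h$. No assumption is made on symmetry, energy or Morse index. In dimension $n\ge4$ the same holds below each energy level when $\frac{n+2}{n-2}<p<\frac{n+1}{n-3}$. We also show that, on every compact manifold of dimension $n\geq3$ and for every $p>5$, there is a nonempty open set of functions $h$ for which $\Delta_g+h$ is coercive and the equation has no solution.
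\end{abstract}

\section{Introduction}

The Yamabe problem, and more generally the prescription of the scalar curvature in a conformal class, lead to the equation
\[
(E_h)\qquad \Delta_gu+hu=fu^p,\qquad u>0,
\]
on a compact Riemannian manifold $(M,g)$ of dimension $n\ge3$, with $p=\frac{n+2}{n-2}$. Here $\Delta_g=-\dv\nabla$. Two questions have guided its study.

\begin{center}
\emph{Is there a solution whenever $\Delta_g+h$ is coercive?\\ Are the solutions bounded a priori?}
\end{center}

For $f>0$ and $1<p<\frac{n+2}{n-2}$ both answers are positive, by minimization and by the theorem of B. Gidas and J. Spruck \cite{GS}. At the critical exponent, minimization works under the strict inequality of T. Aubin \cite{Au}. The critical functions of E. Hebey and M. Vaugon \cite{HV}, extended to nonconstant $f$ in the thesis of S. Collion \cite{Co}, mark the limit of this method. That thesis ends with the question of solvability for an arbitrary $h$. For $f=1$, nonminimizing solutions were obtained by A. Bahri and H. Brezis \cite{BB} by topological methods; see \cite{CM} for recent progress. The second question has grown into the compactness theory of \cite{LZ,Dr,KMS,He}.

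As Collion observes, much less is known for larger exponents. Solutions have been constructed in the presence of symmetries \cite{PV}, or for $p$ close to one of the two exponents
\[
p_1=\frac{n+2}{n-2},\qquad p_2=\frac{n+1}{n-3}\quad(p_2=\infty\text{ if }n=3),
\]
see \cite{MPV,DPV}. Bounds in $L^\infty$ are available under restrictions on the Morse index, see \cite{FZ}. With a bound on the energy one has only partial regularity, by the work of F. Pacard \cite{Pa}, K. Wang and J. Wei \cite{WW}, and H. Fu, W. Wang and Z. Zhang \cite{FWZ}. Blow-up with bounded energy does occur, as in the radial examples of D. Joseph and T. Lundgren \cite{JL}.

In those examples blow-up takes place at a single value of the parameter. We show that this reflects a general fact: for $p_1<p<p_2$, blow-up with bounded energy is exceptional on every manifold, and in dimension three there is no other kind of blow-up. We also show that the first question has a negative answer on every manifold when $p>5$.

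\medskip\noindent
\textbf{Data.} The manifold $(M,g)$ is smooth, compact, connected, without boundary, of dimension $n\ge3$. We fix a smooth function $f>0$ and an exponent $p>p_1$. The functions $h$ are smooth, and a solution is a smooth positive solution. Its energy is $\mathcal E(u)=\int_Mfu^{p+1}dv_g$. It is nondegenerate if $\Delta_g+h-pfu^{p-1}$ is injective. We write $\lambda_1(h)$ for the first eigenvalue of $\Delta_g+h$, and
\[
\PP=\{h\in C^\infty(M):\lambda_1(h)>0\}.
\]
Testing with the first eigenfunction shows that a solution $u$ can exist only if $h\in\PP$, and that $\max fu^{p-1}\ge\lambda_1(h)$. Finally we set
\[
\alpha=\frac2{p-1},\qquad \sigma=n-2-2\alpha,\qquad A^{p-1}=\alpha(n-2-\alpha).
\]
Then $\sigma>0$, and $\sigma<1$ if and only if $p<p_2$. The function $A|y|^{-\alpha}$ solves $\Delta u=u^p$ in $\R^n\setminus\{0\}$.

The first definition follows the terminology of \cite{He}.

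\begin{definition}
Let $0<\Lambda\le\infty$. A function $h$ is \emph{unstable at level $\Lambda$} if there are functions $h_i$ converging uniformly to $h$, and solutions $u_i$ of $(E_{h_i})$, with $\mathcal E(u_i)\le\Lambda$ and $\max u_i\to\infty$. The set of these functions is denoted by $\U_\Lambda$. We put $\U=\U_\infty$, and call $h$ \emph{stable} if $h\notin\U$.
\end{definition}

Thus $h$ is stable when a single $L^\infty$ bound holds for all the solutions of all the equations close to $(E_h)$.

\begin{definition}
A \emph{balanced singular solution} of $(E_h)$ is a smooth positive solution on $M\setminus\Sigma$, where $\Sigma$ is finite and nonempty, such that near each $x\in\Sigma$
\[
u=Af(x)^{-\frac1{p-1}}\rho^{-\alpha}\,(1+O(\rho)),\qquad \rho=d_g(x,\cdot).
\]
\end{definition}

\section{Statement of the results}

The space $C^\infty(M)$ carries its usual topology. Our main result concerns dimension three, where it covers all supercritical exponents.

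\begin{theorem}\label{t1}
Let $n=3$ and $p>5$. Then $\U$ is closed and nowhere dense in $C^\infty(M)$. There is an open and dense subset $\mathcal G$ of $\PP$ such that every $h\in\mathcal G$ is stable and $(E_h)$ has only finitely many solutions, all nondegenerate. Their number is locally constant on $\mathcal G$.
\end{theorem}

In higher dimensions we obtain the same conclusion below each energy level, in the whole range between the two exponents.

\begin{theorem}\label{t2}
Let $n\ge3$, $p_1<p<p_2$ and $\Lambda<\infty$. Then $\U_\Lambda$ is closed and nowhere dense in $C^\infty(M)$. For $h$ in an open and dense subset of $\PP$, the equation $(E_h)$ has only finitely many solutions of energy at most $\Lambda$, all nondegenerate.
\end{theorem}

Both theorems rest on a description of the concentration phenomenon.

\begin{theorem}\label{t3}
Let $p_1<p<p_2$, and let $h_i,u_i$ be as in Definition 1, with $\Lambda<\infty$ if $n\ge4$. Then a subsequence of $(u_i)$ converges to a balanced singular solution of $(E_h)$, strongly in $H^1(M)$ and in $C^1_{loc}(M\setminus\Sigma)$.
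\end{theorem}

We turn to existence. A modification of $h$ in an arbitrarily small ball can destroy all the solutions.

\begin{theorem}\label{t4}
Let $n\ge3$ and $p>5$. Let $h_0\in\PP$ and let $O\subset M$ be open and nonempty. There is $h\in\PP$, with $h\le h_0$ and $h=h_0$ outside $O$, such that $(E_{h'})$ has no solution for any $h'$ sufficiently close to $h$ in the uniform norm.
\end{theorem}

It follows that the exceptional set in Theorem \ref{t1} is never empty. Like the critical functions of \cite{HV,Co}, the unstable functions form a frontier which certain paths must cross.

\begin{theorem}\label{t5}
Let $n\geq3$ and $p>5$. Every continuous path in $C^\infty(M)$ from a function given by Theorem \ref{t4} to a function outside $\PP$ meets $\U$. If $n=3$, then $\U\subset\PP$ and $\PP\setminus\U$ is disconnected.
\end{theorem}

\noindent\textbf{Principle of the proofs.}
The first half of the proof of Theorem \ref{t3} adapts Euclidean ideas. The monotonicity formula is due to Pacard \cite{Pa}, strong convergence in the Euclidean case to Wang and Wei \cite{WW}, and the classification of the singular profiles to M.-F. Bidaut-V\'eron and L. V\'eron \cite{BVV}. The choice of a good sphere in the Pohozaev identity goes back to \cite{SZ,So}.

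The decisive point is the remainder $O(\rho)$ in Definition 2. A singular solution may in general carry a term of relative size $\rho^{1-\sigma}$, which represents a force applied at the singular point. A limit of smooth solutions carries no such force. Once this term is excluded, each singular point contributes $-(n+1)$ to the index of the linearized equation, while moving the point gives back only $n$. The index is therefore negative, and a transversality argument in the manner of S. Smale \cite{Sm} applies. This count agrees with the result of J. D\'avila and L. Dupaigne \cite{DD}, who continued the singular Gelfand solution to perturbed balls by adjusting one parameter. Index counts at cone points also underlie the generic regularity theorem of \cite{LW} for minimal hypersurfaces.

For Theorem \ref{t4} we dig a well of Hardy type in $h_0$. It forces every solution to be small in $L^1$, hence uniformly small away from the center of the well. Near the center a Pohozaev identity takes over. In dimension $n\ge4$, the passage from $L^1$ to $L^\infty$ needs an auxiliary estimate. We prove it in the Appendix by the entropy method of \cite{DGPR}.

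\section{Three tools}

We first reduce to $f=1$. Put $\varphi=f^{-1/(p-p_1)}$, $\tilde g=\varphi^{4/(n-2)}g$ and $\tilde h=\varphi^{-p_1}(\Delta_g\varphi+h\varphi)$. Then $u$ solves $(E_h)$ if and only if $v=u/\varphi$ solves $\Delta_{\tilde g}v+\tilde hv=v^p$. This change preserves the energy, coercivity, nondegeneracy and Definition 2. The map $h\mapsto\tilde h$ is the multiplication by a positive function followed by a translation. So all five statements are invariant, and \emph{we assume from now on that $f=1$}.

\subsection{The change of scale}

In this section $|h|\le H$. The constants $C$ and the small radius $r_0$ depend only on $(M,g)$, $p$ and $H$, and $r\le r_0$. A solution in a ball means a solution in a neighborhood of the closed ball. We write $\rho=d_g(x,\cdot)$ and $u_\rho$ for the radial derivative.

The function
\[
u_{x,r}(y)=r^\alpha u(\exp_x(ry))
\]
solves an equation of the same type, with potential $O(r^2)$, for a metric which differs from the Euclidean one by $O(r^2)$ in $C^k_{loc}$, for every $k$. The following quantities are invariant under this change of scale:
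\[
N(x,r)=r^{-\sigma}\int_{B_r(x)}\Big(|\nabla u|^2+u^{p+1}+\frac{u^2}{r^2}\Big),\qquad
P(x,r)=r^{\alpha p-n}\int_{B_r(x)}u^p .
\]
We write $N_u$ and $P_u$ when $u$ has to be specified.

\begin{lemma}\label{l1}
A solution in $B_{2r}(x)$ satisfies $P(x,r)\le C$ and $P(x,r)\le Cr^{\alpha-n}\int_{B_{2r}(x)}u$.
\end{lemma}

\begin{proof}
Rescale to $r=1$. Let $\xi\in C_c^\infty(B_2)$ be a cut-off function equal to $1$ on $B_1$, and let $k=2p/(p-1)$. Testing with $\xi^k$ gives
$\int u^p\xi^k\le C\int u\,\xi^{k-2}\le C(\int u^p\xi^k)^{1/p}$.
\end{proof}

\subsection{The monotonicity formula}

The stress tensor $T=du\otimes du-\big(\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}\big)g$ satisfies $\dv T=hu\,du$. Hence, for every vector field $X$,
\begin{equation}\label{poh}
\int_{\partial B_s}T(X,\nabla\rho)=\int_{B_s}\big(\langle T,\nabla X\rangle+hu\,Xu\big).
\end{equation}
The field $X=\rho\nabla\rho$ satisfies $\nabla X=g+O(\rho^2)$.

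\begin{lemma}\label{l2}
A solution in $B_r(x)$ satisfies
\begin{gather}
N(x,r)\le Cr^{1-\sigma}\int_{\partial B_r(x)}\big(|\nabla u|^2+r^{-2}u^2\big),\label{sph}\\
\sup_{s\le r}N(x,s)+\int_{B_r(x)}\rho^{-\sigma}\Big(u_\rho+\frac{\alpha u}\rho\Big)^2\le CN(x,r).\label{mon}
\end{gather}
\end{lemma}

\begin{proof}
Put $a(s)=\int_{B_s}|\nabla u|^2$, $b(s)=\int_{B_s}u^{p+1}$, $c(s)=\int_{\partial B_s}u^2$ and $N=N(x,s)$. The trace and Poincar\'e inequalities give $c\le Cs^{\sigma+1}N$ and $s^\sigma N\le C(a+b+c/s)$. Multiply the equation by $u$, use \eqref{poh} with $X=\rho\nabla\rho$, and differentiate $c$. Up to errors $O(s^{\sigma+2}N)$, we obtain
\begin{align*}
a-b&=\int_{\partial B_s}uu_\rho,\\
\frac{n-2}2a-\frac n{p+1}b&=s\int_{\partial B_s}\Big(\frac12|\nabla u|^2-u_\rho^2-\frac{u^{p+1}}{p+1}\Big),\\
c'&=2\int_{\partial B_s}uu_\rho+\frac{n-1}sc .
\end{align*}
Since $\frac{n-2}2>\frac n{p+1}$, the first two identities give \eqref{sph} when $r_0$ is small.

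Now let
\[
W(s)=s^{-\sigma}\Big(\frac a2-\frac b{p+1}+\frac{\alpha c}{2s}\Big).
\]
As $n-2-\sigma=2\alpha$ and $n-\sigma=\alpha(p+1)$, the three identities give
\begin{equation}\label{Wp}
W'(s)=s^{-\sigma}\int_{\partial B_s}\Big(u_\rho+\frac{\alpha u}s\Big)^2+O(sN).
\end{equation}
Fix $\kappa$ with $\frac1{2(p+1)}<\kappa<\frac1{p+3}$. The same identities give
\[
W-\kappa(s^{-\sigma}c)'=s^{-\sigma}\Big[\Big(\frac12-2\kappa\Big)a+\Big(2\kappa-\frac1{p+1}\Big)b+\frac{1-\kappa(p+3)}{p-1}\,\frac cs\Big]+O(s^2N).
\]
The three coefficients are positive, so the right side is at least $N/C$. Since $u$ is smooth, $N$, $W$ and $s^{-\sigma}c$ tend to $0$ with $s$. In particular $N^*=\sup_{s\le r}N(x,s)$ is finite. For $s\le r$ we obtain, using \eqref{Wp} in the last step,
\[
N(x,s/2)\le\frac Cs\int_0^sN\le\frac Cs\int_0^sW\le CN(x,r)+Cr^2N^* .
\]
Also $N(x,s)\le CN(x,r)$ for $r/2\le s\le r$. Hence $N^*\le CN(x,r)$ if $r_0$ is small. Integrating \eqref{Wp} from $0$ to $r$ completes the proof of \eqref{mon}.
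\end{proof}

\begin{lemma}\label{l3}
There is $\ve_0>0$ such that a solution in $B_r(x)$ with $N(x,r)\le\ve_0$ satisfies $u\le(8/r)^\alpha$ on $B_{r/4}(x)$.
\end{lemma}

\begin{proof}
By \eqref{mon}, $N(y,s)\le C\ve_0$ for $y\in B_{r/2}(x)$ and $s\le r/2$. Let $y$ be a maximum point of $(r/2-\rho)^\alpha u$ in $B_{r/2}(x)$. Suppose that the maximum exceeds $2^\alpha$, and put $s=u(y)^{-1/\alpha}$. Then $u_{y,s}(0)=1$ and $u_{y,s}\le2^\alpha$ on the unit ball. The interior gradient estimate gives $N(y,s)\ge1/C$, which is impossible for small $\ve_0$.
\end{proof}

\subsection{The choice of a sphere}

\begin{lemma}\label{l4}
Let $p_1<p<p_2$.

(i) For every $L>0$ there is $\ve(L)>0$ such that a solution in $B_r(x)$ with $N(x,r)\le L$ and $P(x,r)\le\ve(L)$ satisfies $u\le(16/r)^\alpha$ on $B_{r/8}(x)$.

(ii) If $n=3$, every solution in $B_{2r}(x)$ satisfies $N(x,r/2)\le C$.
\end{lemma}

\begin{proof}
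Rescale to $r=1$, and write $N(t)=N(x,t)$ and $P=P(x,1)$. Since $p<p_2$, we can choose $\ell$ with $\frac{2(n-1)}{n+1}<\ell<\frac{p+1}p$. Then $\ell>1$, the space $W^{1,\ell}$ embeds in $L^2$ on spheres of dimension $n-1$, and $\vartheta=p(\ell-1)$ lies in $(0,1)$.

Let $\frac12\le t<t'\le1$ and $\tau=t'-t$. By H\"older's inequality,
\[
Q:=\int_{B_{t'}}u^{p\ell}\le CP^{1-\vartheta}N(t')^\vartheta .
\]
The Calder\'on--Zygmund estimate gives $\|u\|^\ell_{W^{2,\ell}(B_{t+\tau/2})}\le C\tau^{-2\ell}(Q+Q^{1/p})$. By Fubini's theorem, for some $s\in(t,t+\tau/2)$ the integral of $(|\nabla^2u|+|\nabla u|+u)^\ell$ over $\partial B_s$ is at most $C\tau^{-1}$ times this bound. The Sobolev inequality on $\partial B_s$ and \eqref{sph} yield
\[
N(t)\le C\tau^{-6}\big(Q+Q^{1/p}\big)^{2/\ell}.
\]
With $t=\frac12$ and $t'=1$, this gives $N(\frac12)\le\ve_0$ when $N(1)\le L$ and $P$ is small. So (i) follows from Lemma \ref{l3}.

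If $n=3$, we may take $\ell$ so close to $1$ that $2\vartheta<\ell$. By Lemma \ref{l1}, $P\le C$. Young's inequality then gives $N(t)\le\frac12N(t')+C(t'-t)^{-C}$, and the usual iteration on the radii proves (ii).
\end{proof}

\section{The concentration phenomenon: proof of Theorem \ref{t3}}

\subsection{Setup}

By Lemma \ref{l4}(ii), the energies $\mathcal E(u_i)$ are bounded also when $n=3$. By the equation, $(u_i)$ is bounded in $H^1\cap L^{p+1}$. Lemma \ref{l2} gives a constant $L$ such that
\begin{equation}\label{mor}
N_{u_i}(x,r)\le L\qquad\text{for all }x\in M,\ r\le r_0 .
\end{equation}
Along a subsequence, $u_i\to u$ weakly in $H^1\cap L^{p+1}$ and strongly in $L^2\cap L^p$. By lower semicontinuity, $u$ satisfies \eqref{mor}, and for every $x$
\begin{equation}\label{hom}
\int_{B_{r_0}(x)}\rho^{-\sigma}\big(u_\rho+\alpha u/\rho\big)^2<\infty .
\end{equation}
Let $\ve=\ve(L)$. Lemma \ref{l4}(i) shows that
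\begin{equation}\label{crit}
P_u(x,r)<\ve\quad\Longrightarrow\quad u_i\le(16/r)^\alpha\ \text{ on }B_{r/8}(x)\text{ for large }i .
\end{equation}
Define
\[
\Sigma=\{x\in M:\ P_u(x,r)\ge\ve\text{ for all }r\le r_0\}.
\]
This set is closed. By \eqref{crit}, $u_i\to u$ in $C^1_{loc}(M\setminus\Sigma)$, and $u$ solves the equation there. Since $\max u_i\to\infty$, the set $\Sigma$ is not empty.

\subsection{The singular points are isolated and radial}

Fix $x\in\Sigma$ and any sequence $r_k\to0$. Along a subsequence, $v_k=u_{x,r_k}$ converges to a function $v\geq0$, weakly in $H^1_{loc}\cap L^{p+1}_{loc}(\R^n)$ and strongly in $L^p_{loc}$. We have $\int_{B_1}v^p\ge\ve$. The integral in \eqref{hom} is scale invariant and converges, so $v$ is homogeneous of degree $-\alpha$.

Let $\frac12\le|y|\le2$ and $s\le\frac14$. The ball $B_s(y)$ lies in a spherical shell of width $2s$, so homogeneity gives $\int_{B_s(y)}v^{p+1}\le Cs$. By H\"older's inequality,
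\[
s^{\alpha p-n}\int_{B_s(y)}v^p\le Cs^{(1-\sigma)p/(p+1)} .
\]
As $\sigma<1$, we can fix $s$ so small that $P_u(\exp_x(r_ky),sr_k)<\ve$ for all such $y$ and all large $k$. Then the corresponding annuli in $M$ do not meet $\Sigma$, and by \eqref{crit} the $v_k$ are uniformly bounded on $\{\frac12\le|y|\le2\}$.

By elliptic estimates and the maximum principle, $v=|y|^{-\alpha}w(y/|y|)$, where $w$ is a smooth positive solution of
\[
\Delta_\Sp w+A^{p-1}w=w^p
\]
on the unit sphere $\Sp\subset\R^n$, and $v_k\to v$ smoothly near $\Sp$. We use the following theorem \cite[Theorem 6.1]{BVV}: \emph{on the unit sphere of dimension $m\ge2$, if $1<p<\frac{m+2}{m-2}$ and $0<(p-1)\lambda\le m$, then every positive solution of $\Delta w+\lambda w=w^p$ is constant.} It applies with $m=n-1$, because $p<p_2$ and
\[
(p-1)A^{p-1}=n-2+\sigma<n-1 .
\]
Hence $w=A$.

The sequence $r_k$ was arbitrary. Therefore $x$ is isolated in $\Sigma$, and $u_{x,r}\to A|y|^{-\alpha}$ smoothly near $\Sp$ as $r\to0$. It follows that $\Sigma$ is finite and that $u>0$ on the connected set $M\setminus\Sigma$. By \eqref{mor}, $\int_{B_r(x)}|\nabla u_i|^2\le Lr^\sigma$, so $u_i\to u$ strongly in $H^1(M)$.

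\subsection{The balancing condition}

Fix $x\in\Sigma$. For large $t$ and $\theta\in\Sp$, put
\[
z(t,\theta)=u_{x,e^{-t}}(\theta)-A,\qquad R(t)=\max_{\theta}\big(|z|+|\nabla z|\big)^2+e^{-2t},
\]
where $\nabla$ is the gradient on the cylinder. We know that $z$ and its derivatives tend to $0$. The equation reads
\begin{equation}\label{cyl}
z_{tt}-\sigma z_t-\Delta_\Sp z+(n-2+\sigma)z=O(z^2)+O(e^{-2t}).
\end{equation}
If $Y$ is a spherical harmonic of degree $j$, the left side vanishes on $e^{-\zeta t}Y$ exactly when
\[
\zeta(\zeta+\sigma)=j(j+n-2)-(n-2+\sigma).
\]
The roots are the following:
\begin{equation}\label{roots}
\begin{array}{ll}
j=0:&\text{two nonreal roots with real part }-\sigma/2;\\
j=1:&1-\sigma\ \text{ and }\ -1;\\
j\ge2:&\zeta_j\ \text{ and }\ -\sigma-\zeta_j,\ \text{ where }1<\zeta_2<\zeta_3<\cdots.
\end{array}
\end{equation}
We must exclude the root $1-\sigma$, and this is where we use that $u$ is a limit of smooth solutions.

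Let $X=\partial/\partial y^l$ in normal coordinates at $x$, so that $|\nabla X|\le C\rho$. Apply \eqref{poh} to $u_i$ on $B_r(x)$. By \eqref{mor}, the right side is $O(r^{\sigma+1})$. Let $i\to\infty$ on the left side, and rescale, which multiplies it by $r^{1-\sigma}$. For $v=u_{x,r}$ we find
\[
\int_\Sp\Big[\Big(\frac12v_\rho^2-\frac12|\nabla_\Sp v|^2+\frac{v^{p+1}}{p+1}\Big)\theta^l+v_\rho\,\nabla_\Sp v\cdot\nabla_\Sp\theta^l\Big]=O(r^2).
\]
With $r=e^{-t}$ we have $v=A+z$ and $v_\rho=-\alpha A-\alpha z-z_t$ on $\Sp$. The terms of order zero in $z$ have integral $0$. The terms of order one give
\[
\alpha A\int_\Sp\big[(\alpha z+z_t)+(n-2-\alpha)z-(n-1)z\big]\theta^l .
\]
We conclude that
\begin{equation}\label{bal}
\int_\Sp(z_t-z)\,\theta^l=O(R(t)),\qquad l=1,\dots,n .
\end{equation}

\subsection{The rate of convergence}

Let $m(t)=\|z(t,\cdot)\|_{L^2(\Sp)}$ and let $t_0$ be large. We decompose $z$ in spherical harmonics and use the variation of constants, recalling that $z$ is bounded. For the degree $0$ we use \eqref{cyl}, and for the degree $1$ we use \eqref{bal}. In both cases all nonzero homogeneous solutions are unbounded, so we integrate from $+\infty$. For a degree $j\ge2$, the Green function of \eqref{cyl} is bounded by $e^{-\zeta_2|t-s|}$, and the bounded homogeneous solution is $e^{-\zeta_jt}$. Hence, for $t\ge t_0$,
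\begin{equation}\label{duh}
m(t)\le C(t_0)e^{-\zeta_2t}+C\int_{t_0}^te^{-\zeta_2(t-s)}R(s)\,ds+C\int_t^\infty e^{-\sigma(s-t)/2}R(s)\,ds,
\end{equation}
with $C$ independent of $t_0$. Local elliptic estimates for \eqref{cyl} give
\begin{equation}\label{ell}
\max_\theta\big(|z|+|\nabla z|\big)(t,\theta)\le C\sup_{|s-t|\le1}m(s)+Ce^{-2t}.
\end{equation}

For $\delta>0$ let $K_\delta=\sup_{t\ge t_0-1}m(t)/(e^{-t}+\delta)$, which is finite. Let $\eta$ be the supremum of $|z|+|\nabla z|$ over $t\ge t_0$. By \eqref{ell},
\[
R(s)\le C(\eta K_\delta+1)(e^{-s}+\delta)\qquad\text{for }s\ge t_0 .
\]
Since $\zeta_2>1$, inserting this in \eqref{duh} gives $K_\delta\le C(t_0)+C\eta K_\delta$, with constants independent of $\delta$. Choose $t_0$ such that $C\eta\le\frac12$, and let $\delta\to0$. We obtain $m(t)=O(e^{-t})$, and then $z=O(e^{-t})$ by \eqref{ell}. This means that $u=A\rho^{-\alpha}(1+O(\rho))$, and Theorem \ref{t3} is proved. \qed

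\section{Unstable functions are exceptional: proof of Theorems \ref{t1} and \ref{t2}}

\subsection{A transversality lemma}

We need the following form of Smale's theorem \cite{Sm}, with a conclusion in $C^\infty(M)$.

\begin{lemma}\label{l5}
Let $Z$ and $Y$ be Banach spaces, with $Z$ separable. Let $\F$ be a $C^1$ map from an open subset of $C^1(M)\times Z$ to $Y$. Let $\mathcal Z$ be a set of zeros $(h,z)$ of $\F$, with $h$ smooth, at each of which

(a) $D_z\F$ is Fredholm of index at most $0$ and is not onto;

(b) $D_h\F(C^\infty(M))$ is dense in $Y$.

\noindent Then the projection of $\mathcal Z$ is meager in $C^\infty(M)$.
\end{lemma}

\begin{proof}
By separability it suffices to work near one point $(h_0,z_0)\in\mathcal Z$. Let $K=\ker D_z\F$ at this point. By (b), there is a finite dimensional space $V\subset C^\infty(M)$ which $D_h\F$ maps isomorphically onto a complement of the image of $D_z\F$. By (a), $\dim K\le\dim V$ and $V\ne0$. Write $C^1(M)=V'\oplus V$ and $Z=K\oplus K'$ with closed complements. By the implicit function theorem, the nearby zeros are the points
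\[
\big(h_0+w+\psi(w,\kappa),\ z_0+\kappa+\chi(w,\kappa)\big),
\]
where $w\in V'$ and $\kappa\in K$ are small, and $\psi$ and $\chi$ are $C^1$ maps with values in $V$ and $K'$.

At these zeros we still have $D_h\F(V)+D_z\F(K')=Y$. Differentiation in $\kappa$ shows that the image of $D_h\F\circ D_\kappa\psi$ lies in the image of $D_z\F$. So $D_z\F$ is onto whenever $D_\kappa\psi$ is onto. The part of $\mathcal Z$ near $(h_0,z_0)$ therefore projects into
\[
\Gamma=\{h_0+w+\psi(w,\kappa):\ \|w\|\le\ve,\ \|\kappa\|\le\ve,\ D_\kappa\psi(w,\kappa)\text{ is not onto}\}.
\]
This set is closed in $C^1(M)$, because $\kappa$ ranges over a compact set. Sard's theorem holds for $C^1$ maps from $K$ to $V$, since $\dim K\le\dim V$. Hence $\Gamma$ meets each translate of $V$ in a null set. Thus $\Gamma\cap C^\infty(M)$ is closed in $C^\infty(M)$ and has empty interior.
\end{proof}

\subsection{The index of a balanced singular solution}

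\begin{proposition}\label{p1}
Let $p_1<p<p_2$. The set of functions $h$ for which $(E_h)$ has a balanced singular solution is meager in $C^\infty(M)$.
\end{proposition}

\begin{proof}
The space of finite subsets of $M$ with $k$ elements has a countable base. So it suffices to treat singular sets close to a fixed set $\Sigma=\{x_1,\dots,x_k\}$, where $k\ge1$.

\emph{First step: the functional setting.} Let $\varrho$ be a smooth positive function on $M\setminus\Sigma$, equal to $d_g(x_j,\cdot)$ near each $x_j$. The metric $\hat g=\varrho^{-2}g$ has $k$ asymptotically cylindrical ends. Fix $q>n$ and $\delta\in(1-\sigma,1)$, and put
\[
\mathcal X=\varrho^{\delta-\alpha}W^{2,q}(M\setminus\Sigma,\hat g),\qquad
\mathcal Y=\varrho^{\delta-\alpha-2}L^q(M\setminus\Sigma,\hat g).
\]
For small $\xi=(\xi_j)\in\bigoplus_jT_{x_j}M\simeq\R^{nk}$, let $x_j'=\exp_{x_j}\xi_j$, and let $I_j$ be the parallel transport from $x_j$ to $x_j'$. Choose diffeomorphisms $\Phi_\xi$ of $M$, depending smoothly on $\xi$, with $\Phi_0=\mathrm{id}$ and
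\[
\Phi_\xi=\exp_{x_j'}\circ I_j\circ\exp_{x_j}^{-1}
\]
in a fixed neighborhood of $x_j$. The normal coordinates of $g$ at $x_j$ are then also normal coordinates for $g_\xi=\Phi_\xi^*g$. Define
\[
\F(h,\xi,v)=\Delta_{g_\xi}u+(h\circ\Phi_\xi)u-u^p,\qquad u=A\varrho^{-\alpha}+v,
\]
for $h\in C^1(M)$, small $\xi$, and $v\in\mathcal X$ such that $\inf\varrho^\alpha u>0$.

This is a $C^1$ map from an open set into $\mathcal Y$. Indeed, $\Delta_{g_\xi}(A\varrho^{-\alpha})-(A\varrho^{-\alpha})^p$ is $O(\varrho^{-\alpha})$, together with its derivatives in $\xi$, and $\varrho^{-\alpha}\in\mathcal Y$. The nonlinear term is handled by the embedding $W^{2,q}(\hat g)\subset L^\infty\cap L^q(\hat g)$. Finally, $(h,\xi)\mapsto h\circ\Phi_\xi$ is $C^1$ with values in $C^0(M)$.

Consider a balanced singular solution with singular set $\Phi_\xi(\Sigma)$ and with $h$ smooth. By elliptic estimates on the cylinder, the bound $z=O(e^{-t})$ extends to all derivatives. Since $\delta<1$, the pull-back of this solution by $\Phi_\xi$ gives a zero of $\F$. Let $\mathcal Z$ be the set of these zeros.

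\emph{Second step: the index.} At a point of $\mathcal Z$,
\[
D_v\F=\mathcal L:=\Delta_{g_\xi}+h\circ\Phi_\xi-pu^{p-1}.
\]
On each end, the coefficients of $\varrho^2\mathcal L$ converge, with all their derivatives, to those of a translation invariant elliptic operator. Its indicial roots, that is, the exponents $\gamma$ of its solutions $\varrho^\gamma Y(\theta)$, are the numbers $\zeta-\alpha$ with $\zeta$ as in \eqref{roots}.

We apply the theorem of R. Lockhart and R. McOwen \cite{LM}: \emph{if $\gamma$ is not the real part of an indicial root, then $\mathcal L:\varrho^\gamma W^{2,q}\to\varrho^{\gamma-2}L^q$ is Fredholm, with kernel and index $\ind(\gamma)$ independent of $q\in(1,\infty)$. For two such weights $\gamma'<\gamma$, the difference $\ind(\gamma')-\ind(\gamma)$ is the number of indicial roots with real part in $(\gamma',\gamma)$, counted with multiplicity over all the ends.}

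The operator $\mathcal L$ is formally self-adjoint for $dv_{g_\xi}$, which is comparable to $\varrho^ndv_{\hat g}$. Its cokernel at the weight $\gamma$ is therefore its kernel at the weight $2-n-\gamma$, and $\ind(2-n-\gamma)=-\ind(\gamma)$.

For $\gamma=\delta-\alpha$ we have $2-n-\gamma=(-\sigma-\delta)-\alpha$. So we must count the roots $\zeta$ with real part in $(-\sigma-\delta,\delta)$. Since $1-\sigma<\delta<1$, these are the two roots of degree $0$, and the two roots of degree $1$ with multiplicity $n$ each. Hence $-2\ind(\gamma)=(2+2n)k$, that is,
\[
\ind D_v\F=-(n+1)k,\qquad \ind D_{(\xi,v)}\F=-(n+1)k+nk=-k<0 .
\]

\emph{Third step: conclusion.} Condition (a) of Lemma \ref{l5} holds, with $Z=\R^{nk}\times\mathcal X$. We have $D_h\F(\dot h)=(\dot h\circ\Phi_\xi)u$, and $u$ is smooth and positive on $M\setminus\Sigma$. So $D_h\F(C^\infty(M))$ contains $C_c^\infty(M\setminus\Sigma)$, which is dense in $\mathcal Y$. This is (b).
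\end{proof}

\subsection{End of the proof}

We prove the two theorems together, allowing $\Lambda=\infty$ when $n=3$. A diagonal argument shows that $\U_\Lambda$ is closed. By Theorem \ref{t3} and Proposition \ref{p1} it is meager. By Baire's theorem it is nowhere dense.

Let $\mathcal G$ be the set of $h\in\PP\setminus\U_\Lambda$ all of whose solutions of energy at most $\Lambda$ are nondegenerate. Apply Lemma \ref{l5} to $\F(h,u)=\Delta_gu+hu-u^p$, defined for positive $u\in W^{2,q}(M)$, with values in $L^q(M)$. It shows that the set of $h$ which have a degenerate solution is meager. So $\mathcal G$ is dense in $\PP$.

Let $h\in\mathcal G$ and $h_i\to h$, and let $u_i$ be solutions of $(E_{h_i})$ of energy at most $\Lambda$. They are uniformly bounded, and $\max u_i^{p-1}\ge\lambda_1(h_i)\to\lambda_1(h)>0$. So a subsequence converges in $C^2$ to a solution of $(E_h)$ of energy at most $\Lambda$, and this solution is nondegenerate. It follows that $\mathcal G$ is open. Taking $h_i=h$, we see that the solutions of energy at most $\Lambda$ form a compact set of isolated points, hence a finite set. When $\Lambda=\infty$, the same compactness and the implicit function theorem show that their number is locally constant. \qed

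\section{Equations without solutions: proof of Theorem \ref{t4}}

We shall use the following fact.

\begin{lemma}\label{l6}
Let $p>5$. Let $u_i$ be solutions of $(E_{h_i})$ in an open set $\Omega\subset M$, where the $h_i$ are locally uniformly bounded. If $u_i\to0$ in $L^1_{loc}(\Omega)$, then $u_i\to0$ locally uniformly in $\Omega$.
\end{lemma}

\begin{proof}
By elliptic estimates it suffices to show that the $u_i$ are locally uniformly bounded. For $n=3$ this follows from Lemmas \ref{l1} and \ref{l4}. In any dimension it follows from Proposition \ref{p2} of the Appendix and Lemma \ref{l3}.
\end{proof}

\subsection{The potential}

Fix $x_0\in O$, and let $\rho=d_g(x_0,\cdot)$ and $B_s=B_s(x_0)$. Put $\gamma_*=\frac{n-2}2$. Since $\alpha<\gamma_*$, we can choose $\gamma$, $\beta$ and $\beta'$ with
\[
\alpha<\gamma<\gamma_*,\qquad \gamma(n-2-\gamma)<\beta<\beta'<\gamma_*^2 .
\]
Expanding $\int_{B_s}|\nabla\varphi+\gamma_*\varphi\nabla\rho/\rho|^2\ge0$ gives the Hardy inequality
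\begin{equation}\label{hardy}
\int_{B_s}\Big(\frac{\gamma_*^2}{\rho^2}-C\Big)\varphi^2\le\int_{B_s}|\nabla\varphi|^2+\frac{\gamma_*}s\int_{\partial B_s}\varphi^2 .
\end{equation}
Write $I_h(\varphi)=\int_M(|\nabla\varphi|^2+h\varphi^2)$. We claim that, for small $R$,
\begin{equation}\label{coer}
\beta'\int_{B_R}\rho^{-2}\varphi^2\le I_{h_0}(\varphi)\qquad\text{for all }\varphi\in H^1(M).
\end{equation}
Otherwise \eqref{coer} fails for some $R_i\to0$ and $\varphi_i$, with $I_{h_0}(\varphi_i)=1$ and $\varphi_i\rightharpoonup\varphi$. Since $\int_{B_{R_i}}\rho^{-2}\varphi^2\to0$, we get $\liminf\beta'\int_{B_{R_i}}\rho^{-2}(\varphi_i-\varphi)^2\ge1$. But $\limsup\int|\nabla(\varphi_i-\varphi)|^2\le1$, and $\varphi_i-\varphi\to0$ in $L^2(B_s)$ and in $L^2(\partial B_s)$ for fixed $s$. This contradicts \eqref{hardy}, as $\beta'<\gamma_*^2$.

Fix such an $R$ with $B_R\subset O$. Let $\psi\in C_c^\infty(B_R)$ satisfy $0\le\psi\le1$ and $\psi=1$ on $B_{R/2}$. Let $\eta>0$ be a small number, to be fixed in terms of $n$, $p$ and $\beta$. Choose a smooth $\chi:\R\to[0,\beta]$ which vanishes near $-\infty$, equals $\beta$ on $[0,\infty)$, and satisfies $|\chi'|\le\eta$. Define
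\[
V_\ve=-\rho^{-2}\chi\big(\log(\rho/\ve)\big),\qquad h_\ve=h_0+\psi V_\ve .
\]
The function $h_\ve$ is smooth, is at most $h_0$, and equals $h_0$ outside $O$. It belongs to $\PP$ by \eqref{coer}.

We show that, for small $\ve$, no function $h$ with $\|h-h_\ve\|_\infty\le\ve$ admits a solution. Suppose on the contrary that, along a sequence $\ve\to0$, we have such functions $h$ and solutions $u$. We fix a small radius $s<R/2$, independent of $\ve$.

\subsection{The contradiction}

\emph{First step: $u$ tends to $0$ away from $x_0$.} Let $m=\min_{\partial B_s}u$. On the annulus $\{\ve\le\rho\le s\}$ we have, for each fixed $\tau$,
\[
(\Delta_g+h)\rho^{-\tau}=\big(\tau(n-2-\tau)-\beta+O(\rho^2)\big)\rho^{-\tau-2}.
\]
For small $s$, this is negative when $\tau=\gamma$ and positive when $\tau=\gamma_*$. The maximum principle holds, since $\Delta_g+h$ is coercive. It gives
\[
u\ge ms^\gamma\big(\rho^{-\gamma}-\ve^{\gamma_*-\gamma}\rho^{-\gamma_*}\big)\qquad\text{for }\ve\le\rho\le s .
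\]
In particular $u\ge cm\ve^{-\gamma}$ for $2\ve\le\rho\le3\ve$. On the other hand, multiplying the equation by $\varphi^2/u$ gives $\int u^{p-1}\varphi^2\le I_h(\varphi)$. For a cut-off function $\varphi$ supported in the last annulus, this yields $(m\ve^{-\gamma})^{p-1}\le C\ve^{-2}$. Hence
\[
m\le C\ve^{\gamma-\alpha}\to0 .
\]
There is a constant $H>0$ with $h\le H$ for all $\ve$. So $\Delta_gu+Hu\ge0$ on $M$. The Green function of $\Delta_g+H$ has a positive lower bound, which gives $\int_Mu\le C\min_Mu\le Cm$. By Lemma \ref{l6}, $u\to0$ locally uniformly in $M\setminus\{x_0\}$.

\medskip
\emph{Second step: the energy in $B_s$ is controlled from the boundary.} Put
\begin{gather*}
J=\int_{B_s}\big(|\nabla u|^2+u^{p+1}+\rho^{-2}u^2\big),\qquad
Q=\int_{B_s}\big(|\nabla u|^2+V_\ve u^2\big),\\
\mathcal B=\int_{\partial B_s}\big(|\nabla u|^2+u^{p+1}+u^2\big).
\end{gather*}
Let $\mathcal R$ denote any quantity bounded by $Cs^2J+C(s)\mathcal B$. In $B_s$ we have $h=V_\ve+O(1)$. For $X=\rho\nabla\rho$,
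\[
\dv(V_\ve X)=(n-2)V_\ve-\rho^{-2}\chi'+O(1).
\]
Multiply the equation by $u$. Then use \eqref{poh}, integrating the term $V_\ve u\,Xu$ by parts. We obtain
\[
Q-\int_{B_s}u^{p+1}=\mathcal R,\qquad
\frac{n-2}2Q-\frac n{p+1}\int_{B_s}u^{p+1}=\frac12\int_{B_s}\rho^{-2}\chi'u^2+\mathcal R .
\]
Thus
\[
\Big(\frac{n-2}2-\frac n{p+1}\Big)Q\le\frac\eta2J+\mathcal R .
\]
Since $V_\ve\geq-\beta\rho^{-2}$ and $\beta<\gamma_*^2$, the first identity and \eqref{hardy} give $J\le C(n,\beta)Q+\mathcal R$. With $\eta$ and $s$ small, we conclude that
\begin{equation}\label{JB}
J\le C(s)\mathcal B .
\end{equation}

\emph{Third step: passage to the limit.} The function $w=u/m$ solves
\[
\Delta_gw+(h-u^{p-1})w=0,\qquad\min_{\partial B_s}w=1 .
\]
By the first step and the Harnack inequality, a subsequence converges in $C^1_{loc}(M\setminus\{x_0\})$ to a positive solution $w_0$ of $\Delta_gw_0+h_*w_0=0$, where $h_*=h_0-\beta\psi\rho^{-2}$. In particular $\mathcal B\le Cm^2$. By \eqref{JB}, $w$ is bounded in $H^1(M)$, so $w_0\in H^1(M)$.

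The space $C_c^\infty(M\setminus\{x_0\})$ is dense in $H^1(M)$, and $I_{h_*}$ is continuous on $H^1(M)$. Hence $I_{h_*}(w_0)=0$. But \eqref{coer} gives $I_{h_*}(w_0)\ge(1-\beta/\beta')I_{h_0}(w_0)>0$. This contradiction proves Theorem \ref{t4}. \qed

\section{Existence of unstable functions: proof of Theorem \ref{t5}}

Let $(h^\tau)_{0\le\tau\le1}$ be a continuous path such that $h^0\in\PP$ has no solution and $h^1\notin\PP$. Suppose that the path avoids $\U$. By compactness of $[0,1]$, all the solutions along the path are smaller than some constant $R$. Choose $K>0$ with $h^\tau+K\ge1$ for all $\tau$, and consider on $C^0(M)$ the compact maps
\[
\Psi_\tau(u)=(\Delta_g+h^\tau+K)^{-1}(Ku_++u_+^p).
\]
Their fixed points are $0$ and the solutions of $(E_{h^\tau})$. So the Leray--Schauder degree of $\mathrm{id}-\Psi_\tau$ on the ball of radius $R$ does not depend on $\tau$.

For $\tau=0$ the only fixed point is $0$. If $u=\vartheta\Psi_0(u)$ with $0\le\vartheta\le1$ and $u\ne0$, then $u>0$ and $\Delta_gu+h^0u\le u^p$, whence $\max u^{p-1}\ge\lambda_1(h^0)$. On a small ball we may therefore deform $\Psi_0$ to $0$, and the degree is $1$.

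For $\tau=1$ and $\vartheta>0$, consider the equation $u-\Psi_1(u)=\vartheta(\Delta_g+h^1+K)^{-1}1$. A solution would be positive and would satisfy $\Delta_gu+h^1u=u^p+\vartheta$. This is impossible, since $\lambda_1(h^1)\le0$. So the degree is $0$, a contradiction.

Now let $n=3$ and $h\in\U$. By Theorem \ref{t3}, $(E_h)$ has a positive weak solution in $H^1\cap L^{p+1}$. Testing with the first eigenfunction gives $h\in\PP$. Take $h^0$ from Theorem \ref{t4}, and put $h^1=h^0-\lambda_1(h^0)$. Then $h^1\notin\PP$, so $h^1\notin\U$. As $\U$ is closed, $h^1+\tau\notin\U$ for $0\le\tau\le\tau_0$, with some $\tau_0>0$. By the first part, $h^0$ and $h^1+\tau_0$ lie in different components of the open set $\PP\setminus\U$. \qed

\section{Remarks and questions}

The condition $p<p_2$ is used three times: in the choice of a sphere, in the isolation of the singular points, and in the classification of their profile. For $p\ge p_2$, concentration can take place along curves. We do not know whether $\U_\Lambda$ is then nowhere dense.

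For $n\ge4$, Theorem \ref{t2} says nothing about sequences of unbounded energy, and Theorem \ref{t4} does not cover the range $p_1<p\le5$. Lemma \ref{l6} is false for $p=5$ in every dimension, as one sees in a flat ball from the three-dimensional bubbles, regarded as functions on $\R^n$. For $p_1<p<p_2$ and $\Lambda<\infty$, the proof of Theorem \ref{t4}, with Lemma \ref{l4}(i) in place of Lemma \ref{l6}, still gives functions $h\in\PP$ with no solution of energy at most $\Lambda$.

Finally, the radial examples of \cite{JL} suggest a question about the frontier itself.

\begin{center}
\emph{In dimension three, does $(E_h)$ have infinitely many solutions\\ for a typical function $h$ in $\U$?}
\end{center}

\appendix
\section{Appendix: an energy estimate for $p>5$}

We keep the conventions of Section 3.

\begin{proposition}\label{p2}
Let $n\ge3$ and $p>5$. There are $r_1>0$ and $C$ such that every solution in $B_{4r}(x)$, with $r\le r_1$, satisfies
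\[
N(x,r)\le Cr^{\alpha-n}\int_{B_{4r}(x)}u .
\]
\end{proposition}

The idea is that, for $p>5$, the averaged stress tensor has rank at least $n-2$. This prevents the energy from concentrating on sets of smaller dimension, in the spirit of \cite{ADHR}. The third step below follows the entropy method of G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler \cite{DGPR}, which builds on work of Gennaioli and Rindler.

\begin{proof}
It suffices to prove that, for every $\eta>0$, such solutions satisfy
\begin{equation}\label{eta}
N(x,r/4)\le\eta N(x,r)+C_\eta r^{\alpha-n}\int_{B_{2r}(x)}u .
\end{equation}
Indeed, let $\Theta$ be the supremum of $s^nN(y,s)$ over the pairs with $d_g(x,y)+4s\le4r$. It is finite. Cover $B_s(y)$ by a bounded number of balls $B_{s/8}(y_j)$ with $y_j\in B_s(y)$, and apply \eqref{eta} to the pairs $(y_j,s/2)$. This gives $\Theta\le C\eta\Theta+C_\eta r^\alpha\int_{B_{4r}(x)}u$, and we take $\eta$ small.

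Suppose that \eqref{eta} fails for some $\eta$. Constants may now depend on $\eta$, but $r_1$ will not. After rescaling, we have a sequence of solutions in $B_4\subset\R^n$, for metrics within $O(r_1^2)$ of the Euclidean one in $C^2$, such that
\[
N(0,\tfrac14)\ge\eta N(0,1),\qquad m:=\int_{B_2}u=o\big(N(0,\tfrac14)\big).
\]
By Lemma \ref{l1}, $m\le C$ and $\int_{B_1}u^p\le Cm$. Hence also $\int_{B_1}u^2\le Cm$. Fix a cut-off function $\phi\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$, and put
\[
\mu=\phi^2\big(|\nabla u|^2+u^{p+1}\big),\qquad E=\int_{\R^n}\mu\,dy,\qquad\lambda=(E/m)^{2/3},\qquad t_0=\lambda^{1-p}.
\]
Then
\begin{equation}\label{par}
N(0,1)\le CE,\qquad\lambda\to\infty,\qquad\lambda m=o(E),\qquad E\le C\lambda^{3/2}.
\end{equation}
A subscript $t$ will denote the convolution with the heat kernel $(4\pi t)^{-n/2}e^{-|y|^2/4t}$.

\medskip
\emph{First step: truncation.} For $L>0$ let $G_L(u)=\int_0^u\min(s,L)\,ds$, so that $G_L(u)\le Lu$. Test the equation with $\phi^2\min(u,L)$, and integrate the term $\nabla\phi^2\cdot\nabla G_L(u)$ by parts. Since $u^{p+1}\le Lu^p$ where $u\le L$, we find
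\begin{equation}\label{trunc}
\int_{\{u\le L\}}\mu\le CLm .
\end{equation}
Next, let
\[
D=\phi^2\big(|\nabla u|^2-u^{p+1}\big)=-\phi^2\big(\Delta_g(u^2/2)+hu^2\big),
\]
and write $u^2/2=G_\lambda(u)+w$ with $w=\frac12(u-\lambda)_+^2$. The equation and \eqref{trunc} give $\|\phi^2\Delta_gG_\lambda(u)\|_{L^1}\le C\lambda m$. Moving the derivatives onto the heat kernel, we have
\[
\|(\phi^2\Delta_gw)_{t_0}\|_{L^1}\le Ct_0^{-1}\int_{B_1}w\le Ct_0^{-1}\lambda^{2-p}\int_{B_1}u^p\le C\lambda m .
\]
Since the heat semigroup contracts $L^1$,
\begin{equation}\label{equi}
\|D_t\|_{L^1}\le C\lambda m=o(E)\qquad\text{for all }t\ge t_0 .
\end{equation}

\emph{Second step: the rank of the stress tensor.} Consider the symmetric matrices $\mathbf T=(\phi^2T^{jk})$ and $\nu=(\phi^2\partial_ju\,\partial_ku)$, and let $F$ be the Euclidean divergence of $\mathbf T$. We have $|\mathbf T|\le C\mu$ and $|F|\le C\phi(|\nabla u|^2+u^{p+1}+u|\nabla u|)$. By the Cauchy--Schwarz inequality and \eqref{par},
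\begin{equation}\label{force}
\int\frac{|F_t|^2}{\mu_t}\le\int_{\{\phi>0\}}\frac{|F|^2}\mu\le CE .
\end{equation}
Let $\vartheta=\frac12-\frac1{p+1}$. The hypothesis $p>5$ means that $\vartheta>\frac13$. By the definition of $T$,
\[
\mathbf T_t=\nu_t-\Big(\vartheta\tr\nu_t+\frac{D_t}{p+1}\Big)\mathrm{Id}+O(r_1^2\mu_t),\qquad
2\tr\nu_t=\mu_t+D_t+O(r_1^2\mu_t).
\]
The matrix $\nu_t$ is nonnegative, so at least $n-2$ of its eigenvalues are at most $\frac13\tr\nu_t$. Hence there is $c_0=c_0(n,p)>0$ with the following property when $r_1$ is small. Wherever $|D_t|\le c_0\mu_t$, the bounded matrix
\[
\mathbf B=\mathbf T_t/\mu_t
\]
has at least $n-2$ eigenvalues below $-c_0$. By \eqref{equi}, the remaining set has $\mu_t$-mass $o(E)$, uniformly for $t\ge t_0$.

\medskip
\emph{Third step: an upper bound for the entropy.} Put
\[
\ell=\log\mu_t,\qquad I(t)=\int|\nabla\ell|^2\mu_t,\qquad K(t)=\int|\nabla\mathbf B|^2\mu_t .
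\]
The integrations by parts below are justified because $\mu$ has compact support: $\mu_t$ has Gaussian decay, and the derivatives of $\ell$ and $\mathbf B$ grow at most polynomially. As $\mu_t$ and $\mathbf T_t$ solve the heat equation,
\[
\frac d{dt}\int\mu_t\log\mu_t=-I,\qquad\frac d{dt}\int|\mathbf B|^2\mu_t=-2K .
\]
In particular $\int_{t_0}^1K\,dt\le CE$. The function $e^{|y|^2/4t}\mu_t$ is log-convex, so $\nabla^2\ell\ge-\frac1{2t}\mathrm{Id}$. Finally, $\dv(\mu_t\mathbf B)=F_t$ gives
\begin{equation}\label{Bl}
\mathbf B\nabla\ell=F_t/\mu_t-\dv\mathbf B .
\end{equation}

Fix $\ve=\frac1{8(p-1)}$. Let $\Pi=\tau(\tau+\mathbf B^2)^{-1}$, where $\tau=\ve c_0^2/n$. Then $0\le\Pi\le\mathrm{Id}$, $|\nabla\Pi|\le C|\nabla\mathbf B|$, and $|(\mathrm{Id}-\Pi)\xi|\le C|\mathbf B\xi|$ for all $\xi\in\R^n$. By the second step, $\int\mu_t\tr\Pi\le(2+\ve+o(1))E$. Write
\[
I=\int\langle\Pi\nabla\ell,\nabla\mu_t\rangle+\int\langle(\mathrm{Id}-\Pi)\nabla\ell,\nabla\ell\rangle\mu_t .
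\]
We integrate by parts in the first term, and use \eqref{Bl} and \eqref{force} in the second. This gives
\[
I\le\frac1{2t}\int\mu_t\tr\Pi+C\sqrt I\,\sqrt{K+E}.
\]
So, far enough in the sequence, $I\le(1+\ve)E/t+C(K+E)$ for $t_0\le t\le1$. We integrate in $t$ and use $\mu_1\le E$. The probability density $\omega=\mu_{t_0}/E$ satisfies
\begin{equation}\label{up}
\int\omega\log\omega\le(1+\ve)\log\frac1{t_0}+C=\Big(p-\frac78\Big)\log\lambda+C .
\end{equation}

\emph{Fourth step: a lower bound for the entropy.} Let
\[
\Omega=\{u>8^\alpha\lambda\}\cap\{\phi>\lambda^{-1/16}\}.
\]
By \eqref{trunc} and \eqref{par}, the complement of $\Omega$ has $\mu$-mass $o(E)$. Put $s=\sqrt{t_0}$. Then $s^{-\alpha}=\lambda$, $s^{\sigma-n}=\lambda^{p+1}$ and $s\le\lambda^{-2}$.

Let $y\in\Omega$. By Lemma \ref{l3}, $N(y,s)>\ve_0$. H\"older's inequality then gives $\int_{B_s(y)}(|\nabla u|^2+u^{p+1})\ge cs^\sigma$. On this ball $\phi\ge\frac12\lambda^{-1/16}$. So, for each fixed $R$,
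\[
\mu_{t_0}(y')\ge c(R)\lambda^{p+1-1/8}\qquad\text{whenever }|y'-y|\le Rs .
\]
Far enough in the sequence, all these points $y'$ belong to $\mathcal A=\{\mu_{t_0}\ge\lambda^{p+3/4}\}$. The mass of the heat kernel at time $t_0$ outside the ball of radius $Rs$ tends to $0$ as $R\to\infty$. Therefore $\int_{\mathcal A}\omega\to1$.

On $\mathcal A$ we have $\omega\ge c\lambda^{p-3/4}$, by \eqref{par}. The negative part of $\omega\log\omega$ has bounded integral, because $\omega$ has bounded second moment. Hence
\[
\int\omega\log\omega\ge\Big(p-\frac34-o(1)\Big)\log\lambda-C .
\]
This contradicts \eqref{up}, since $\lambda\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler: Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, Geom. Funct. Anal. 29, 2019.

\bibitem{Au} T. Aubin: \'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire, J. Math. Pures Appl. 55, 1976.

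\bibitem{BB} A. Bahri, H. Brezis: Non-linear elliptic equations on Riemannian manifolds with the Sobolev critical exponent, in Topics in Geometry, Birkh\"auser, 1996.

\bibitem{BVV} M.-F. Bidaut-V\'eron, L. V\'eron: Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations, Invent. Math. 106, 1991.

\bibitem{CM} H. Chen, L. Ma: Positive solutions of Yamabe-type equations with general potentials, arXiv:2610.34417.

\bibitem{Co} S. Collion: Fonctions critiques et \'equations aux d\'eriv\'ees partielles elliptiques sur les vari\'et\'es riemanniennes compactes, th\`ese, Universit\'e Paris VI, 2004.

\bibitem{DD} J. D\'avila, L. Dupaigne: Perturbing singular solutions of the Gelfand problem, Commun. Contemp. Math. 9, 2007.

\bibitem{DPV} J. D\'avila, A. Pistoia, G. Vaira: Bubbling solutions for supercritical problems on manifolds, arXiv:1403.2513.

\bibitem{DGPR} G. De Philippis, L. Gennaioli, A. Pigati, F. Rindler: Scale-invariant bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality, arXiv:2609.34573.

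\bibitem{Dr} O. Druet: Compactness for Yamabe metrics in low dimensions, Int. Math. Res. Not., 2004.

\bibitem{FZ} A. Figalli, Y. R.-Y. Zhang: Uniform boundedness for finite Morse index solutions to supercritical semilinear elliptic equations, arXiv:2106.10959.

\bibitem{FWZ} H. Fu, W. Wang, Z. Zhang: Quantitative stratification and sharp regularity estimates for supercritical semilinear elliptic equations, arXiv:2408.06726.

\bibitem{GS} B. Gidas, J. Spruck: A priori bounds for positive solutions of nonlinear elliptic equations, Comm. Partial Differential Equations 6, 1981.

\bibitem{He} E. Hebey: Compactness and Stability for Nonlinear Elliptic Equations, European Mathematical Society, 2014.

\bibitem{HV} E. Hebey, M. Vaugon: From best constants to critical functions, Math. Z. 237, 2001.

\bibitem{JL} D. Joseph, T. Lundgren: Quasilinear Dirichlet problems driven by positive sources, Arch. Rational Mech. Anal. 49, 1973.

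\bibitem{KMS} M. Khuri, F. Marques, R. Schoen: A compactness theorem for the Yamabe problem, J. Differential Geom. 81, 2009.

\bibitem{LW} Y. Li, Z. Wang: Minimal hypersurfaces for generic metrics in dimension 8, arXiv:2205.01047.

\bibitem{LZ} Y. Y. Li, M. Zhu: Yamabe type equations on three dimensional Riemannian manifolds, Commun. Contemp. Math. 1, 1999.

\bibitem{LM} R. Lockhart, R. McOwen: Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 12, 1985.

\bibitem{MPV} A. M. Micheletti, A. Pistoia, J. V\'etois: Blow-up solutions for asymptotically critical elliptic equations on Riemannian manifolds, Indiana Univ. Math. J. 58, 2009.

\bibitem{Pa} F. Pacard: Partial regularity for weak solutions of a nonlinear elliptic equation, Manuscripta Math. 79, 1993.

\bibitem{PV} A. Pistoia, G. Vaira: Supercritical problems on manifolds, arXiv:1309.2661.

\bibitem{SZ} J. Serrin, H. Zou: Non-existence of positive solutions of Lane--Emden systems, Differential Integral Equations 9, 1996.

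\bibitem{Sm} S. Smale: An infinite dimensional version of Sard's theorem, Amer. J. Math. 87, 1965.

\bibitem{So} P. Souplet: The proof of the Lane--Emden conjecture in four space dimensions, Adv. Math. 221, 2009.

\bibitem{WW} K. Wang, J. Wei: Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems, Int. Math. Res. Not., 2015.

\end{thebibliography}
\end{document}
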